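\documentclass[12pt,letterpaper,reqno]{amsart}

\usepackage{mathptmx}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Hb}{H_{\mathrm b}}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
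\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}

\title[Hereditary Lowering by Factor Maps]{Hereditary Lowering of Entropy by Factor Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a countably infinite amenable group act on a compact metric space $X$ with finite topological entropy. We prove two theorems. First, for every $t>0$ there is a single continuous factor map $\varphi\colon X\to Y$ such that
\[
h_{\varphi_*\mu}(Y)=\min\{t,h_\mu(X)\}
\]
for every ergodic measure $\mu$, and $\varphi$ is a measure isomorphism whenever $0<h_\mu(X)<t$. Thus $\varphi$ truncates the entropy of all subsystems at the level $t$. In particular, the question of Shub and Weiss on lowering finite entropy has an affirmative answer for all such groups. Second, $X$ has a base of open sets whose boundaries are null for every ergodic measure of positive entropy. Neither theorem assumes freeness, markers or finite dimension. Both hold relative to an arbitrary factor, provided only that the relative entropy is finite.
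\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $G$ be a countably infinite amenable group. A $G$-system is a compact metric space $X$ on which $G$ acts by homeomorphisms, and $\htop(X)$ denotes its topological entropy. By Sinai's theorem \cite{Sinai1964}, an ergodic transformation has measurable factors of every smaller entropy. Shub and Weiss \cite{ShubWeiss1991} asked what remains of this when factor maps have to be continuous. For $G=\Z$ they lowered the entropy of uniquely ergodic systems, and they exhibited a system all of whose nontrivial factors have infinite entropy. Lindenstrauss obtained factors of all intermediate entropies for finite-dimensional $\Z$-systems \cite{Lindenstrauss1995}, and later for systems of zero mean dimension with an infinite minimal factor \cite{Lindenstrauss1999}. Gutman, Lindenstrauss and Tsukamoto \cite{GLT2016} carried the underlying small boundary theorem to $\Z^k$-actions with the marker property. For general amenable groups, McGoff and Pavlov \cite{McGoffPavlov} treated zero-dimensional systems, and recorded the following problem as open.

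\begin{question}[\cite{ShubWeiss1991}; {\cite[Section~1]{McGoffPavlov}}]
\label{ques:SW}
Does every $G$-system of finite positive entropy have a nontrivial factor of strictly smaller entropy?
\end{question}

A parallel theory lowers entropy over subsets. Huang, Ye and Zhang \cite{HYZ2010,HYZ2014} realized every intermediate value on a compact subset of a $\Z$-system, and asked whether this can be done hereditarily, inside any given compact set. Wang \cite{Wang2026} proved that it can when the entropy is finite, and that it cannot when some ergodic measure has infinite entropy.

The factor problem has a hereditary form too, in which one map must serve all subsystems. If $\varphi$ maps $X$ onto a system of entropy $t$, then a subsystem or an ergodic measure of entropy $s$ has an image of entropy at most $\min\{t,s\}$. We ask whether every further loss can be avoided.

\begin{question}
\label{ques:hereditary}
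Given a $G$-system of finite entropy and $t>0$, is there a factor map which attains this bound for all subsystems and all ergodic measures simultaneously?
\end{question}

Both questions have affirmative answers. We state our two results in relative form. For a factor map $X\to Z$, write $h_\mu(X|Z)$ for the relative entropy of an invariant measure $\mu$, and $\htop(X|Z)$ for the relative topological entropy. The absolute case is that of a one-point system $Z$.

\begin{theorem}
\label{thm:factor}
Let $X\to Z$ be a factor map of $G$-systems with $\htop(X|Z)<+\infty$, and let $t>0$. Then this map is a composition of factor maps $X\xrightarrow{\varphi}Y\to Z$ such that, for every ergodic measure $\mu$ on $X$,
\begin{enumerate}
\item $h_{\varphi_*\mu}(Y|Z)=\min\{t,h_\mu(X|Z)\}$;
\item if $0<h_\mu(X|Z)<t$, then $\varphi\colon(X,\mu)\to(Y,\varphi_*\mu)$ is a measure isomorphism.
\end{enumerate}
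\end{theorem}

\begin{theorem}
\label{thm:boundary}
Let $X\to Z$ be a factor map of $G$-systems with $\htop(X|Z)<+\infty$. Then $X$ has a base of open sets $U$ such that $\mu(\partial U)=0$ for every ergodic measure $\mu$ with $h_\mu(X|Z)>0$.
\end{theorem}

To our knowledge, Theorem~\ref{thm:factor} is new even for the full shift on two symbols over $\Z$. The base $Z$ may have infinite entropy or positive mean dimension. In the absolute case, for $t\leq\htop(X)$, the theorem gives
\[
\htop(Y)=t,\qquad \htop(X|Y)=\htop(X)-t,
\]
so it lowers entropy over a factor and over its compact fibres by complementary amounts (Corollary~\ref{cor:absolute}).

The examples in \cite{ShubWeiss1991,Lindenstrauss1995} show that finiteness of entropy cannot simply be omitted. Measures of zero entropy cannot be included in Theorem~\ref{thm:boundary}, even for free actions: the free isometric $\Z$-action of Dranishnikov and Levin fails the small boundary property \cite[Theorem~5.1 and Corollary~10.2]{Meyerovitch2026}.

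Section~\ref{sec:preliminaries} fixes notation and recalls Kieffer's formula for entropy in terms of a random order. Section~\ref{sec:boundaries} proves Theorem~\ref{thm:boundary}. We perturb a function by distant translates of one observable, and show that each perturbation removes a fixed amount of entropy from the measures that still charge its zero set. Section~\ref{sec:factor} proves Theorem~\ref{thm:factor}. We adjoin information to a factor wherever a local estimate of its entropy is below $t$, and use Theorem~\ref{thm:boundary} to make the outcome continuous.

\section{Preliminaries}
\label{sec:preliminaries}

Logarithms are natural, and $\Hb(s)=-s\log s-(1-s)\log(1-s)$. The identity of $G$ is $e$, and $(W_n)$ is a two-sided F{\o}lner sequence. The group acts on a product space $A^G$ by $(g\omega)_{g'}=\omega_{g'g}$. We denote by $\cM(X)$ the compact convex set of invariant Borel probability measures, and by $\cM^e(X)$ the set of ergodic ones. We refer to \cite{KerrLi2016,WardZhang1992} for the entropy theory of amenable groups, and to \cite{CoverThomas2006} for the inequalities of Gibbs, Fano and Pinsker.

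\subsection{Random orders}

All partitions are finite and measurable. A function with finitely many values is identified with its partition into level sets, and a set $A$ with $\{A,A^c\}$. For $F\subset G$ put $\alpha_F:=\bigvee_{g\in F}g^{-1}\alpha$, regarded as a $\sigma$-algebra if $F$ is infinite.

Let $\Pi_s$ be the random subset of $G\setminus\{e\}$ that contains each element independently with probability $s$. For a probability-preserving action with measure $\mu$ and an invariant $\sigma$-algebra $\cF$, define
\[
\Phi_F^\mu(\alpha|\cF):=\int_0^1\E\,H_\mu(\alpha\,|\,\alpha_{\Pi_s\cap F}\vee\cF)\,ds .
\]
The next lemma is the conditional version of Kieffer's theorem \cite{Kieffer1975}; see also \cite{WardZhang1992,AMR}. We recall its short proof. Here $I_\mu$ denotes the conditional information function.

\begin{lemma}
\label{lem:kieffer}
We have $\Phi_F^\mu(\alpha|\cF)\downarrow\Phi_G^\mu(\alpha|\cF)$ as $F\uparrow G$, and
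\[
\Phi_G^\mu(\alpha|\cF)=\lim_{n\to\infty}\frac{H_\mu(\alpha_{W_n}|\cF)}{|W_n|}
=\inf_{W}\frac{H_\mu(\alpha_W|\cF)}{|W|},
\]
where $W$ ranges over the nonempty finite subsets of $G$. If $\mu$ is ergodic, then $I_\mu(\alpha_{W_n}|\cF)/|W_n|$ converges to this number in $L^1(\mu)$.
\end{lemma}

\begin{proof}
Put $J_F:=\int_0^1\E\,I_\mu(\alpha|\alpha_{\Pi_s\cap F}\vee\cF)\,ds$. Its integral $\Phi_F^\mu(\alpha|\cF)$ decreases with $F$. Martingale convergence for information functions gives $J_F\to J_G$ in $L^1$ as $F\uparrow G$. Order $W$ by independent uniform labels, apply the chain rule in this order, and average over the labels. This gives
\[
I_\mu(\alpha_W|\cF)=\sum_{w\in W}J_{Ww^{-1}}\circ w .
\]
Any given finite set lies in $W_nw^{-1}$ for all but $o(|W_n|)$ elements $w\in W_n$. The assertions follow by integration and by the mean ergodic theorem.
\end{proof}

\subsection{Entropy relative to a base}

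Fix a $G$-system $Z$. A \emph{system over $Z$} is a $G$-system with a continuous equivariant map to $Z$. On any such system, $\cZ$ denotes the preimage of the Borel $\sigma$-algebra of $Z$. For an invariant measure $\mu$, write
\[
h_\mu(\alpha|\beta):=\lim_{n\to\infty}\frac1{|W_n|}H_\mu(\alpha_{W_n}\,|\,\beta_G\vee\cZ),
\]
and omit $\beta$ when it is trivial. Thus \emph{the dynamical entropy $h_\mu$ of a partition is always taken relative to $Z$}. The static entropy $H_\mu$ has no implicit conditioning. Put
\[
h_\mu(X|Z):=\sup_\alpha h_\mu(\alpha),\qquad
\htop(X|Z):=\sup_{\mu\in\cM(X)}h_\mu(X|Z).
\]
For trivial $Z$ the latter is $\htop(X)$, by the variational principle. For $G=\Z$ it is the supremum of the entropies of the fibres \cite{DownarowiczSerafin2002}. We use the following standard facts.

\begin{enumerate}[label=\textup{(E\arabic*)}]
\item $h_\mu(\alpha\vee\beta|\gamma)=h_\mu(\alpha|\gamma)+h_\mu(\beta|\alpha\vee\gamma)$, and $h_\mu(\alpha|\beta)\leq H_\mu(\alpha|\beta_G\vee\cZ)$. In particular, $h_\mu(A)\leq h_\mu(B)+\Hb(\mu(A\triangle B))$ for sets $A$ and $B$.
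\item If $(\beta_k)$ is a refining sequence and $\alpha$ is measurable modulo $\mu$ with respect to $\cZ\vee\bigvee_k(\beta_k)_G$, then $h_\mu(\alpha)\leq\lim_kh_\mu(\beta_k)$.
\item $h_\mu(\alpha|\beta)$ is the average of its values on the ergodic components of $\mu$.
\item If the atoms of $\alpha$ and $\beta$ have $\mu$-null boundaries, then $H_\nu(\alpha|\beta\vee\cZ)$ and $h_\nu(\alpha|\beta)$ are upper semicontinuous at $\nu=\mu$.
\end{enumerate}

Fact (E3) reduces to the absolute case by approximating $\cZ$ with finite partitions. For (E4), take these partitions with $\mu$-null boundaries and use the infimum in Lemma~\ref{lem:kieffer}.

\begin{definition}
A closed subset $D$ of a system $X$ over $Z$ is \emph{negligible} if $\mu(D)=0$ for every $\mu\in\cM^e(X)$ with $h_\mu(X|Z)>0$.
\end{definition}

Translates, closed subsets and finite unions of negligible sets are negligible. Points are negligible, since an ergodic measure with an atom lives on a finite orbit and $G$ is infinite.

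\section{Small boundaries in positive entropy}
\label{sec:boundaries}

Here we prove Theorem~\ref{thm:boundary} by showing that a generic continuous function has a negligible zero set. The use of Baire category follows \cite{Lindenstrauss1999}, where density comes from markers. We obtain density from entropy instead. The measures of positive entropy are first sorted into countably many classes, on each of which one observable $\xi$ is hard to predict. If $f+\tau\,\xi\circ g$ often nearly vanishes, then $f$ often predicts $\xi\circ g$, and for distant $g$ this costs a definite amount of entropy. The cost can be paid only finitely many times. In its use of a finite entropy budget the argument resembles Tao's entropy decrement \cite{Tao2016}.

\subsection{Unpredictable observables}

Let $m$ be the product of Lebesgue measures on $[0,1]^G$.

\begin{definition}
\label{def:class}
For $\xi\in C(X)$ and $\gamma,\theta>0$, let $\cK(\xi,\gamma,\theta)$ be the set of $\mu\in\cM(X)$ with the following property. If $\beta$ is a partition of $X\times[0,1]^G$ with $H_{\mu\times m}(\beta)\leq\gamma$, and $r$ is a real $(\beta_G\vee\cZ)$-measurable function, then
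\[
(\mu\times m)(|\xi-r|<6)\leq\theta .
\]
\end{definition}

The number $6$ is only a normalization. Fix a countable dense subset $\Xi$ of the nonnegative functions in $C(X)$.

\begin{lemma}
\label{lem:classes}
Let $\mu\in\cM^e(X)$ satisfy $h_\mu(X|Z)>0$, and let $\theta>0$. Then $\mu\in\cK(\xi,\gamma,\theta)$ for some $\xi\in\Xi$ and some rational $\gamma>0$.
\end{lemma}

\begin{proof}
Choose $\alpha$ with $a:=h_\mu(\alpha)>0$, and a rational $0<\gamma<\theta a/4$. By Lemma~\ref{lem:kieffer} there is a finite set $W$ such that $I:=I_\mu(\alpha_W|\cZ)$ satisfies
\[
\bigl\|I-a|W|\bigr\|_{L^1(\mu)}+\log2\leq\tfrac14\theta a|W| .
\]
Let $\xi_0$ label the atoms of $\alpha_W$ by distinct positive multiples of $20$. Choose $\xi\in\Xi$ with $\mu(|\xi-\xi_0|\geq1)\leq\theta/2$.

Let $\beta$ and $r$ be as in Definition~\ref{def:class}. Round $r$ to a nearest multiple $r_0$ of $20$, and put $A:=\{r_0=\xi_0\}$ and $p:=(\mu\times m)(A)$. The average of the point mass at $r_0$ and the conditional law of $\xi_0$ given $\cZ$ is a $(\beta_G\vee\cZ)$-measurable probability vector. Gibbs' inequality for this vector gives
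\[
H_{\mu\times m}(\alpha_W|\beta_G\vee\cZ)\leq\log2+\int_{A^c}I\,d(\mu\times m)
\leq\bigl(1-p+\tfrac14\theta\bigr)a|W| .
\]
By Lemma~\ref{lem:kieffer} and (E1), the left side is at least $(a-\gamma)|W|$. Hence $p\leq\theta/2$. If $|\xi-r|<6$ and $|\xi-\xi_0|<1$, then $r_0=\xi_0$. Therefore $(\mu\times m)(|\xi-r|<6)\leq\theta$.
\end{proof}

\subsection{The entropy decrement}

\begin{proposition}
\label{prop:decrement}
Assume that $\htop(X|Z)<+\infty$. Let $\xi\in\Xi$, $\gamma,\theta>0$, $f\in C(X)$ and $0<\varepsilon<1$. There are $f'\in C(X)$ and $\tau>0$ such that $\|f'-f\|_\infty\leq\varepsilon$ and
\[
\mu(|f'|\leq\tau)\leq2\theta\quad\text{for every }\mu\in\cK(\xi,\gamma,\theta).
\]
\end{proposition}

\begin{proof}
We may assume that $\cK:=\cK(\xi,\gamma,\theta)$ is nonempty. Fix an integer $L\geq\max\{1,\|\xi\|_\infty\}$, and $s_0\in(0,1/2)$ with
\begin{equation}
\Hb(s_0)+2s_0\log(L+1)\leq\gamma .
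\label{eq:s0}
\end{equation}
Put $c:=\theta^2s_0^2$ and $H_*:=\htop(X|Z)+\log9$. Choose an integer $N>2H_*/c$, and set
\[
\tau_j:=\varepsilon(L+1)^{-j},\qquad\delta:=\tau_N/2 .
\]
Note that $L\sum_{j\geq1}\tau_j=\varepsilon$.

We first discretize $f$ and $\xi$. Consider the compact system over $Z$
\[
\Omega:=\bigl\{(x,q,q')\in X\times(\delta\Z)^G\times(\delta\Z)^G:
|q_g-f(gx)|\leq\delta,\ |q'_g-\xi(gx)|\leq\delta\ \ \forall g\bigr\}.
\]
Functions on $X$ are also regarded as functions on $\Omega$. Rounding to a nearest grid point, with a fixed rule for ties, defines an equivariant Borel section $\iota\colon X\to\Omega$. Let $Q$ be the clopen partition of $\Omega$ given by $(q_e,q'_e)$. The rounded values of $f(x)$ and $\xi(x)$ leave at most nine possibilities for $(q_e,q'_e)$. Hence
\begin{equation}
h_\nu(Q)\leq H_*\quad\text{for every }\nu\in\cM(\Omega).
\label{eq:budget}
\end{equation}
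The point of finite entropy is that this bound does not depend on $\delta$.

Let $K_0$ be the closure of $\iota_*\cK$ in $\cM(\Omega)$. Suppose that $y\colon\Omega\to\{0,\dots,L\}^2$ is continuous and that $F\subset G$ is finite. For each $P\subset F$, let $r_P$ be a $(y_P\vee\cZ)$-measurable function. We claim that
\begin{equation}
\E\,\nu\bigl(|\xi-r_{\Pi_s\cap F}|<6\bigr)\leq\theta
\qquad(\nu\in K_0,\ 0\leq s\leq s_0).
\label{eq:unpredictable}
\end{equation}
For $\nu=\iota_*\mu$ with $\mu\in\cK$, apply Definition~\ref{def:class} to the partition $\beta$ that records $y(\iota x)$ when $\omega_e<s$, and a blank symbol otherwise. Its static entropy is at most $\gamma$ by \eqref{eq:s0}. Each $r_P$ is a Borel function of $y_P$ and of the point of $Z$. When these functions are continuous, the events in \eqref{eq:unpredictable} are open, so the inequality passes to $K_0$. The general case follows from the theorems of Lusin and Tietze.

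Starting from $f_0:=f$, we shall choose $g_1,g_2,\ldots\in G$ and put
\[
f_j:=f_{j-1}+\tau_j\,\xi\circ g_j,\qquad
K_j:=\{\nu\in K_0:\nu(|f_j|\leq\tau_j)\geq2\theta\}\qquad(j\geq1).
\]
These sets are compact. They decrease, because $|f_j|\leq\tau_j$ implies $|f_{j-1}|\leq(L+1)\tau_j=\tau_{j-1}$. When $K_j\neq\varnothing$, let $H_j:=\max_{\nu\in K_j}h_\nu(Q)$. It suffices to show that, if $j\leq N$ and $K_{j-1}\neq\varnothing$, then $g_j$ can be chosen so that
\begin{equation}
h_\nu(Q)\leq H_{j-1}-c/2\quad\text{for every }\nu\in K_j .
\label{eq:decrement}
\end{equation}
Indeed, \eqref{eq:budget} and the choice of $N$ then force $K_j=\varnothing$ for some $j\leq N$, and we take $f'=f_j$ and $\tau=\tau_j$.

Suppose that $g_1,\dots,g_{j-1}$ have been chosen. The function $\bar f:=q_e+\sum_{i<j}\tau_iq'_{g_i}$ satisfies $|\bar f-f_{j-1}|\leq2\delta\leq\tau_j$. Let $u$ and $v$ be the elements of $\{0,\dots,L\}$ nearest to $-\bar f/\tau_j$ and to $q'_e$, respectively. Then $y:=(u,v)$ is continuous and $Q_G$-measurable, and $|v-\xi|\leq1$. For every choice of $g_j$,
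\begin{equation}
|f_j|\leq\tau_j\ \Longrightarrow\ |\xi\circ g_j+\bar f/\tau_j|\leq2\ \Longrightarrow\ |u-v\circ g_j|\leq4 .
\label{eq:prediction}
\end{equation}
For finite $F\subset G$, put
\[
\Psi_F(\nu):=\Phi_F^\nu(y|\cZ)+h_\nu(Q|y).
\]
These functions are upper semicontinuous by (E4). As $F\uparrow G$ they decrease to $h_\nu(y)+h_\nu(Q|y)=h_\nu(Q)$. By compactness there is a finite $F\ni e$ such that
\begin{equation}
\Psi_F<H_{j-1}+c/2\quad\text{on }K_{j-1}.
\label{eq:dini}
\end{equation}
Choose any $g_j$ with $g_j^{-1}\notin F$.

Fix $\nu\in K_j$ and $s\leq s_0$, and write $y^*=(u^*,v^*):=y\circ g_j^{-1}$. By \eqref{eq:prediction} and invariance, the event $A:=\{|u^*-v|\leq4\}$ has measure at least $2\theta$. For $P\subset F$, condition on $y_P\vee\cZ$. Let $p_P$ be the conditional probability of $A$. Let $\tilde p_P$ be its probability under the product of the conditional laws of $y$ and $y^*$. Then
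\[
\tilde p_P\leq\max_{0\leq n\leq L}\nu\bigl(|v-n|\leq4\,\big|\,y_P\vee\cZ\bigr)
\leq\max_{0\leq n\leq L}\nu\bigl(|\xi-n|<6\,\big|\,y_P\vee\cZ\bigr).
\]
Take for $r_P$ the least integer attaining the last maximum. With $P=\Pi_s\cap F$, inequality \eqref{eq:unpredictable} gives $\E\int(p_P-\tilde p_P)\,d\nu\geq\theta$. By the inequalities of Pinsker and Jensen, the mean conditional mutual information of $y$ and $y^*$ satisfies
\[
\E\bigl[H_\nu(y|y_P\vee\cZ)-H_\nu(y|y^*\vee y_P\vee\cZ)\bigr]
\geq2\,\E\int(p_P-\tilde p_P)^2\,d\nu\geq2\theta^2 .
\]
The element $g_j^{-1}$ belongs to $\Pi_s$ with probability $s$, independently of $\Pi_s\cap F$. Consequently,
\[
\E\,H_\nu(y|y_{\Pi_s\cap F}\vee\cZ)-\E\,H_\nu(y|y_{\Pi_s}\vee\cZ)\geq2\theta^2s .
\]
The left side is nonnegative for $s>s_0$ as well. Integrating over $s\in[0,1]$ gives $\Psi_F(\nu)-h_\nu(Q)\geq c$. Together with \eqref{eq:dini}, this proves \eqref{eq:decrement}.
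\end{proof}

\subsection{Generic zero sets}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
For $\xi\in\Xi$ and rational $\gamma,\theta>0$, consider the set of $f\in C(X)$ for which there is $\tau>0$ with $\mu(|f|\leq\tau)\leq2\theta$ for all $\mu\in\cK(\xi,\gamma,\theta)$. This set is open, and it is dense by Proposition~\ref{prop:decrement}. The intersection of these countably many sets is therefore dense. By Lemma~\ref{lem:classes}, every $f$ in the intersection has a negligible zero set.

Given an open set $V$ and $x\in V$, choose such an $f$ that is positive at $x$ and negative outside $V$. Then $U:=\{f>0\}$ satisfies $x\in U\subset V$ and $\partial U\subset\{f=0\}$.
\end{proof}

\section{The truncating factor}
\label{sec:factor}

We now prove Theorem~\ref{thm:factor}. A rounding lemma first gives neighbourhoods of negligible sets with uniformly small entropy. These allow us to arrange all the information in $X$ along a chain of partitions with arbitrarily small steps. We then estimate the cost of revealing a partition only on the region where a smoothed entropy bound is low. The factor is obtained by repeating this operation infinitely often. A zero--one law shows that an ergodic measure either reaches entropy $t$ or has the whole chain revealed.

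\subsection{Rounding lemmas}

Let $K\subset G$ be finite and $\varepsilon>0$. A continuous function $f\colon X\to[0,1]$ is \emph{$(K,\varepsilon)$-slow} if $\int|f\circ g-f|\,d\nu\leq\varepsilon$ for all $g\in K$ and $\nu\in\cM(X)$.

\begin{lemma}
\label{lem:slow}
For all $\eta,\delta>0$ there are $K$ and $\varepsilon$ with the following property. If $f$ is a $(K,\varepsilon)$-slow function on a system $X$ over $Z$, and $\nu\in\cM(X)$, then some finite-valued Borel function $f'$ satisfies $|f-f'|\leq\delta$ and $h_\nu(f')\leq\eta$.
\end{lemma}

\begin{proof}
Let $f'$ be obtained by rounding $f$ down to the grid $a+\delta\Z$. It takes at most $2+1/\delta$ values. Averaging over $a\in[0,\delta)$, we find $a$ with $\sum_{g\in K}\nu(f'\circ g\neq f')\leq|K|\varepsilon/\delta$. Lemma~\ref{lem:kieffer}, with $W=K$, gives
\[
h_\nu(f')\leq\frac{\log(2+1/\delta)}{|K|}+\max_{g\in K}H_\nu(f'\circ g\,|\,f').
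\]
Choose $K$ large, then $\varepsilon$ small, and use Fano's inequality.
\end{proof}

The next lemma replaces approximations that depend on the measure by one set that works for all measures. Its proof uses a greedy covering in the manner of \cite{OrnsteinWeiss1987}. The treatment of non-free points, by allowing bounded multiplicity and counting patterns with many periods, comes from \cite{McGoffPavlov}.

\begin{lemma}
\label{lem:rounding}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $X$ be a zero-dimensional system over $Z$, and let $f\in C(X)$. There is a clopen set $S$ with $\{f\geq1\}\subset S\subset\{f>0\}$ such that
\[
h_\nu(S)\leq h_\nu(f')+\eta
\]
for every $\nu\in\cM(X)$ and every finite-valued Borel function $f'$ with $|f-f'|\leq\delta$.
\end{lemma}

\begin{proof}
Choose an integer $k\geq4$ with $2/k+\Hb(2/k)\leq\eta$. Put $M:=k^3$ and $\delta:=1/(5M+5)$. Let $\bar f$ be locally constant with $|\bar f-f|\leq\delta$. For $1\leq j\leq M$, set
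\[
E_j:=\{\bar f>5j\delta\},\qquad B_j:=\{|\bar f-5j\delta|\leq2\delta\}.
\]
Each $E_j$ lies between $\{f\geq1\}$ and $\{f>0\}$, and the sets $B_j$ are pairwise disjoint. For any $f'$ as in the statement, $E_j$ agrees with $\{f'>5j\delta\}$ outside $B_j$. Fix a finite $F\subset G$ so large that $\rho:=k^2/|F|$ satisfies $\rho\leq1/2$ and $\Hb(\rho)+\rho\log M\leq1/k$.

We begin with the highly symmetric points. Let $\Sigma$ be the closed set of points $x$ whose name $(\one_{E_1}(gx))_{g\in G}$ is fixed by more than $k$ elements of $FF^{-1}$. A name fixed by a set $\Gamma$ of $k$ elements is constant on the cosets $w\langle\Gamma\rangle$. At most $|W_n|/k+o(|W_n|)$ of these cosets meet $W_n$, because $w\Gamma\subset W_n$ for all but $o(|W_n|)$ elements $w\in W_n$. Thus $\Sigma$ meets at most $2^{|W_n|/k+o(|W_n|)}$ atoms of $(E_1)_{W_n}$. By Lemma~\ref{lem:kieffer} with trivial $\cF$, an ergodic $\nu$ with $\nu(\Sigma)>0$ has $h_\nu(E_1)\leq(\log2)/k$. Since $\Sigma$ is $(E_1)_G$-measurable, (E3) gives
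\[
h_\nu(E_1\cap\Sigma)\leq(\log2)/k<1/k\quad\text{for every }\nu\in\cM(X).
\]
For each $\nu$, the strict bound $1/k$ persists when $\Sigma$ is replaced by a small enough clopen neighbourhood. By (E4) and compactness, there are finitely many clopen sets $N_i\supset\Sigma$ such that
\begin{equation}
\min_ih_\nu(E_1\cap N_i)<1/k\quad\text{for every }\nu\in\cM(X).
\label{eq:symmetric}
\end{equation}
Put $N:=\bigcap_iN_i$.

Next we cover most of $X\setminus N$. For $x\notin N$, no point occurs more than $k$ times in the list $(g^{-1}x)_{g\in F}$. By compactness of $X\setminus N$, a sufficiently fine clopen partition $\{V_1,\dots,V_n\}$ of $X$ satisfies
\[
\#\{g\in F:g^{-1}x\in V_l\}\leq k\qquad(x\notin N,\ 1\leq l\leq n).
\]
Put $R_0:=X\setminus N$, and define clopen sets
\[
C_l:=\bigl\{x\in V_l:\#\{g\in F:gx\in R_{l-1}\}\geq|F|/k\bigr\},\qquad R_l:=R_{l-1}\setminus FC_l .
\]
For $\nu\in\cM(X)$, invariance gives
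\[
\frac{|F|}{k}\,\nu(C_l)\leq\int_{R_{l-1}}\#\{g\in F:g^{-1}x\in C_l\}\,d\nu(x)\leq k\,\nu(R_{l-1}\setminus R_l).
\]
Hence $C:=\bigcup_lC_l$ satisfies $\nu(C)\leq\rho$. Moreover, for every $x\in X$, fewer than $|F|/k$ elements $g\in F$ have $gx\in R_n$. Therefore the set $R_n=X\setminus(N\cup FC)$ has measure at most $1/k$.

For $c\in C$, let $j(c)$ be the least $j$ with $\#\{g\in F:gc\in B_j\}\leq|F|/M$. Put $j=0$ outside $C$. Then $H_\nu(j)\leq1/k$ by the choice of $F$. Define
\[
J(x):=\min\{j(c):c\in C,\ x\in Fc\}\quad\text{for }x\in FC,
\]
and $J(x):=1$ elsewhere. We take the clopen set $S:=\{x:x\in E_{J(x)}\}$.

Given $\nu$ and $f'$, choose $i$ as in \eqref{eq:symmetric}, and let
\[
S':=\{x\in FC:f'(x)>5J(x)\delta\}\cup\bigl((E_1\cap N_i)\setminus FC\bigr).
\]
The set $FC$ and the function $J$ are $j_G$-measurable, so $h_\nu(S')\leq h_\nu(f')+2/k$. The difference $S\triangle S'$ lies in $R_n\cup\{x\in FC:x\in B_{J(x)}\}$. The second of these sets has measure at most $\nu(C)|F|/M\leq1/k$. Thus $\nu(S\triangle S')\leq2/k$, and (E1) completes the proof.
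\end{proof}

\subsection{Sets of uniformly small entropy}
\label{sec:small-sets}

Let $X$ be a system over $Z$. Let $\cA$ be a countable invariant algebra of Borel subsets of $X$ that contains a base of open sets. Its Stone space $\hX$ is a zero-dimensional $G$-system. Every ultrafilter of $\cA$ converges in $X$, and this defines a factor map $p\colon\hX\to X$. Sending a point to its ultrafilter gives an equivariant Borel section $\iota\colon X\to\hX$ of $p$. We identify each clopen set $S\subset\hX$ with $\iota^{-1}S\in\cA$. Interiors, closures and boundaries always refer to $X$.

A set $U\in\cA$ is called \emph{$\eta$-small} if $h_\nu(U)\leq\eta$ for every $\nu\in\cM(\hX)$. We make no assumption on the entropy of $\hX$.

\begin{lemma}
\label{lem:neighbourhood}
Let $D\subset X$ be negligible, let $V\supset D$ be open, and let $\eta>0$. There is an $\eta$-small set $U\in\cA$ with $D\subset\Int U$ and $\overline U\subset V$.
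\end{lemma}

\begin{proof}
Take $\delta$ from Lemma~\ref{lem:rounding} for $\eta/3$. Take $K$ and $\varepsilon$ from Lemma~\ref{lem:slow} for $\eta/3$ and $\delta/2$, with $K$ symmetric. Let $|g|$ be the word length with respect to $K$, infinite outside $\langle K\rangle$, and put $F:=\{g:|g|<1/\varepsilon\}$. Fix a continuous $f_0\colon X\to[0,1]$ that equals $1$ near $D$ and has support in $V$.

Given $\mu\in\cM(X)$, choose a finite-valued $f_\mu\colon X\to[0,1]$ with $|f_\mu-f_0|\leq\delta/2$ whose level sets have $\mu$-null boundaries. Since $FD$ is negligible, (E3) gives $h_\mu(f_\mu\one_{FD})=0$. Hence $h_\mu(f_\mu\one_{O_\mu})<\eta/3$ for some open $O_\mu\supset FD$ with $\mu$-null boundary. By (E4) and compactness, finitely many of these pairs, denoted by $(f_i,O_i)$ with $i\geq1$, satisfy
\begin{equation}
\min_ih_\mu(f_i\one_{O_i})<\eta/3\quad\text{for every }\mu\in\cM(X).
\label{eq:near-D}
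\end{equation}

Choose a continuous $\rho\colon X\to[0,1]$ that equals $1$ near $D$, with $F\supp\rho\subset\bigcap_iO_i$. The function
\[
\kappa(x):=\max_{g\in F}\,(1-\varepsilon|g|)\rho(gx)
\]
equals $1$ near $D$, vanishes outside $\bigcap_iO_i$, and satisfies $|\kappa\circ g-\kappa|\leq\varepsilon$ for $g\in K$. Apply Lemma~\ref{lem:rounding} on $\hX$ to $f:=(\kappa f_0)\circ p$. The resulting set $U\in\cA$ lies between $\{\kappa f_0=1\}$ and $\{\kappa f_0>0\}$, so $D\subset\Int U$ and $\overline U\subset V$.

Let $\nu\in\cM(\hX)$. Choose $i$ as in \eqref{eq:near-D} for $p_*\nu$, and let $\kappa'$ approximate $\kappa\circ p$ as in Lemma~\ref{lem:slow}. The function $f':=\kappa'\cdot\bigl((f_i\one_{O_i})\circ p\bigr)$ satisfies $|f-f'|\leq\delta$ and $h_\nu(f')\leq2\eta/3$. Thus $h_\nu(U)\leq\eta$.
\end{proof}

For clopen partitions of $\hX$, write $P\preceq P'$ if $(P')_F$ refines $P$ for some finite $F\subset G$.

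\begin{lemma}
\label{lem:chain}
There are finite families $\cC_1\subset\cC_2\subset\cdots$ of clopen partitions of $\hX$, containing the trivial partition, such that
\begin{enumerate}
\item $\cC:=\bigcup_k\cC_k$ is totally ordered by $\preceq$;
\item if $P'$ is the successor of $P$ in $\cC_k$, then $h_\nu(P'|P)\leq1/k$ for all $\nu\in\cM(\hX)$;
\item for every $A\in\cA$ there is $P\in\cC$ with $A\preceq P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\preceq P'$, and let $X'$ be the subshift factor of $\hX$ generated by $P'$. Apply Lemma~\ref{lem:neighbourhood} to $X'$, with trivial base and with its algebra of clopen sets. Every point of $X'$ then has a $(1/k)$-small clopen neighbourhood inside its atom of $P'$. Take a finite subcover and pull it back to $\hX$. We obtain $(1/k)$-small sets $U_1,\dots,U_n\preceq P'$ whose join refines $P'$. The partitions $P\vee U_1\vee\dots\vee U_i$ lead from $P$ to a partition equivalent to $P'$, in steps of conditional entropy at most $1/k$.

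Enumerate $\cA=\{A_1,A_2,\dots\}$, and let $\cC_0$ consist of the trivial partition. To obtain $\cC_k$ from $\cC_{k-1}$, append the join of its last member with $A_k$, and subdivide every step as above. Discard any new partition that is equivalent to one already present.
\end{proof}

\subsection{Local entropy bounds}

Let $\alpha$ and $\gamma$ be clopen partitions of $\hX$. We say that $b\in C(\hX)$ \emph{bounds $\alpha$ given $\gamma$} if
\[
h_\nu(\alpha|\gamma)\leq\int b\,d\nu\quad\text{for every }\nu\in\cM(\hX),
\]
and we omit $\gamma$ when it is trivial. The function $\nu\mapsto h_\nu(\alpha)$ is affine and upper semicontinuous. By the Hahn--Banach theorem and the separability of $C(\hX)$, there is a countable family $\cB(\alpha)$ of functions bounding $\alpha$ such that
\begin{equation}
h_\nu(\alpha)=\inf_{b\in\cB(\alpha)}\int b\,d\nu\quad\text{for every }\nu\in\cM(\hX).
\label{eq:bounds}
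\end{equation}

For a partition $\beta$ and a set $S$, let $\beta^S$ consist of $S^c$ and the sets $B\cap S$ with $B\in\beta$. This partition reveals $\beta$ only on $S$.

\begin{lemma}
\label{lem:gluing}
Let $\alpha,\beta,\gamma$ be clopen partitions of $\hX$. Suppose that $a$ bounds $\alpha$ given $\gamma$, and that $b$ bounds $\alpha\vee\beta$ given $\gamma$. For every $\eta>0$ there are $K$ and $\varepsilon$ such that
\[
h_\nu(\alpha\vee\beta^S\,|\,\gamma\vee S)\leq\int\bigl((1-\chi)a+\chi b\bigr)\,d\nu+\eta
\]
for every $(K,\varepsilon)$-slow function $\chi$, every clopen $S\subset\{\chi=1\}$ and every $\nu\in\cM(\hX)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(\chi_n,S_n,\nu_n)$ for some $K_n\uparrow G$ and $\varepsilon_n\to0$. Let $\lambda_n$ be the image of $\nu_n$ under the equivariant map
\[
x\longmapsto\bigl(x,(\chi_n(gx))_g,(\one_{S_n}(gx))_g\bigr)\in\hX\times[0,1]^G\times\{0,1\}^G,
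\]
and let $\lambda$ be a limit point of $(\lambda_n)$. On the product space, denote the two coordinates at $e$ by $\chi$ and $\one_S$. By (E4),
\[
h_\lambda(\alpha\vee\beta^S\,|\,\gamma\vee S)\geq\int\bigl((1-\chi)a+\chi b\bigr)\,d\lambda+\eta .
\]
Modulo $\lambda$, the function $\chi$ is invariant and $S\subset\{\chi=1\}$. So $\chi$ is constant on almost every ergodic component $\lambda'$. If this constant is $1$, the entropy on the left, computed for $\lambda'$, is at most $h_{\lambda'}(\alpha\vee\beta|\gamma)\leq\int b\,d\lambda'$. If it is less than $1$, then $\lambda'(S)=0$. The entropy is then $h_{\lambda'}(\alpha|\gamma)$, which is at most both $\int a\,d\lambda'$ and $\int b\,d\lambda'$. In either case it is at most $\int((1-\chi)a+\chi b)\,d\lambda'$. This contradicts (E3).
\end{proof}

To use this lemma we need a slow cutoff $\chi$ on which $b$ is small on average. Fix a probability vector $(w_g)_{g\in G}$ with positive entries. For $b\in C(\hX)$ and $0<r<1$, put
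\[
\mathsf Tb:=\sum_{g\in G}w_g\,b\circ g,\qquad
\mathsf R_rb:=(1-r)\sum_{n\geq0}r^n\mathsf T^nb .
\]
The operator $\mathsf R_r$ on $C(\hX)$ is linear and positive, and it preserves integrals with respect to invariant measures.

\begin{lemma}
\label{lem:resolvent}
Let $\nu\in\cM(\hX)$ and $\bar b:=\mathsf R_rb$.
\begin{enumerate}
\item $\sum_gw_g\|\bar b\circ g-\bar b\|_{L^2(\nu)}^2\leq4(1-r)\|b\|_\infty^2/r$.
\item $\int\psi(\bar b)\,b\,d\nu\leq\int\psi(\bar b)\,\bar b\,d\nu$ for every continuous nonincreasing $\psi$.
\item If $\nu$ is ergodic, then $\mathsf R_rb\to\int b\,d\nu$ in $L^2(\nu)$ as $r\uparrow1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(1-r)(b-\bar b)=r(\bar b-\mathsf T\bar b)$. Multiplying by $\bar b$ and integrating gives (i). A primitive $\Psi$ of $\psi$ is concave, so
\[
0=\int\bigl(\Psi(\bar b\circ g)-\Psi(\bar b)\bigr)\,d\nu\leq\int\psi(\bar b)(\bar b\circ g-\bar b)\,d\nu .
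\]
Averaging over $g$ and using the same identity gives (ii). Finally, $\mathsf T$ is a contraction of $L^2(\nu)$, and its fixed vectors are $G$-invariant by strict convexity. Hence (iii) is the mean ergodic theorem for Abel averages.
\end{proof}

\subsection{Construction of the factor}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
By Theorem~\ref{thm:boundary}, $X$ has a countable base of open sets with negligible boundaries. Let $\cA$ be the invariant algebra that it generates. Every member of $\cA$ has negligible boundary. Let $\hX$ and $\cC_k$ be as in Section~\ref{sec:small-sets}, and put
\[
t_k:=(1-2^{-k})t,\qquad\eta_k:=t_{k+1}-t_k .
\]

\smallskip
\noindent\emph{Step 1: the recursion.}
We construct refining clopen partitions $\beta_k$ of $\hX$, with $\beta_1$ trivial. We also construct nonnegative functions $c_k^{l,P}\in C(\hX)$, for $l\leq k$ and $P\in\cC_l$, such that
\begin{enumerate}[label=\textup{(\alph*)}]
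\item the constant $t_k$ bounds $\beta_k$;
\item $c_k^{l,P}$ bounds $\beta_k$ given $\beta_l\vee P$, and $c_l^{l,P}=0$.
\end{enumerate}
Stage $k$ treats one task of each of two kinds. A task of the first kind is a triple $(l,P,b)$ with $l\leq k$, $P\in\cC_l$ and $b\in\cB(\beta_l\vee P)$. A task of the second kind is a pair $(B,m)$ with $B\in\cA$, $B\preceq\beta_k$ and $m$ a positive integer. Only countably many tasks become available at each stage. We may therefore schedule them so that each is treated infinitely often.

Let $(l_*,P_*,b)$ and $(B,m)$ be the tasks of stage $k$. Lemma~\ref{lem:neighbourhood} gives an $(\eta_k/3)$-small set $U\in\cA$ with
\begin{equation}
\partial B\subset\Int U,\qquad\overline U\subset\{x:\operatorname{dist}(x,\partial B)<1/m\}.
\label{eq:second-task}
\end{equation}
By (b) and (E1), the function $d:=b+c_k^{l_*,P_*}$ bounds $\beta_k\vee P_*$. List the members of $\cC_k$ up to $P_*$ in increasing order as $P_1,\dots,P_n=P_*$, and choose numbers
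\[
t_k=\tau_0>\tau_1>\dots>\tau_{2n}=t_k-\eta_k .
\]
For $1\leq j\leq2n$, let $\psi_j$ equal $1$ on $(-\infty,\tau_j]$, equal $0$ on $[\tau_{j-1},\infty)$, and be linear in between.

Put $\bar d:=\mathsf R_{r_k}d$, where $1-2^{-k}<r_k<1$. By Lemma~\ref{lem:resolvent}(i), taking $r_k$ close to $1$ makes all the functions $\psi_j(\bar d)$ as slow as we wish. We shall impose finitely many slowness requirements, all depending only on data fixed before $r_k$. The first is $(K_k,2^{-k})$-slowness, where $K_k\uparrow G$ is a fixed exhaustion by finite sets. The second is that Lemmas~\ref{lem:slow} and~\ref{lem:rounding}, applied to $\psi_{2i}(\bar d)$, give $(\eta_k/3n)$-small clopen sets $S_i$ with
\begin{equation}
\{\bar d\leq\tau_{2i}\}\subset S_i\subset\{\bar d<\tau_{2i-1}\}\qquad(1\leq i\leq n).
\label{eq:Si}
\end{equation}
These sets decrease with $i$. For $0\leq i<n$, put $\chi_i:=\psi_{2i+1}(\bar d)$. Then
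\begin{equation}
S_{i+1}\subset\{\chi_i=1\}\quad(i\geq0),\qquad\{\chi_i>0\}\subset S_i\quad(i\geq1).
\label{eq:sandwich}
\end{equation}
Since $\bar d<t_k$ wherever $\chi_i>0$, Lemma~\ref{lem:resolvent}(ii) gives
\begin{equation}
\int\chi_i\,d\;d\nu\leq t_k\int\chi_i\,d\nu\quad\text{for every }\nu\in\cM(\hX).
\label{eq:affordable}
\end{equation}
Define
\[
\beta_{k+1}:=\beta_k\vee U\vee P_1^{S_1}\vee\dots\vee P_n^{S_n}.
\]

We estimate its entropy. Let $0\leq i<n$, let $\gamma$ be a clopen partition with $P_j\preceq\gamma$ for all $j\leq i$, and let $a$ bound $\beta_k$ given $\gamma$. Put $Q:=P_1\vee\dots\vee P_n$. As $Q\preceq P_*$, the function $d$ bounds $\beta_k\vee Q$, and so it also bounds $\beta_k\vee Q$ given $\gamma$. Together with $S_j$, the $\sigma$-algebra $\gamma_G$ determines $P_j^{S_j}$ for $j\leq i$, and $Q^{S_{i+1}}$ determines it for $j>i$. Hence
\[
h_\nu(\beta_{k+1}|\gamma)\leq\tfrac23\eta_k+h_\nu\bigl(\beta_k\vee Q^{S_{i+1}}\,\big|\,\gamma\vee S_{i+1}\bigr).
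\]
If $\chi_i$ is slow enough, Lemma~\ref{lem:gluing} and \eqref{eq:affordable} show that
\begin{equation}
(1-\chi_i)a+t_k\chi_i+\eta_k\quad\text{bounds $\beta_{k+1}$ given $\gamma$.}
\label{eq:update}
\end{equation}
Our last requirement on $r_k$ is that \eqref{eq:update} hold for the finitely many triples $(i,\gamma,a)$ used in the next paragraph.

Taking $i=0$, $\gamma$ trivial and $a=t_k$ gives (a) for $k+1$. For $P\in\cC_k$, put $\chi_k^P:=\chi_i$ if $P=P_i$ with $i<n$, and $\chi_k^P:=0$ if $P_*\preceq P$. For $l\leq k$ and $P\in\cC_l$, define
\begin{equation}
c_{k+1}^{l,P}:=(1-\chi_k^P)\,c_k^{l,P}+t\chi_k^P+\eta_k .
\label{eq:c-recursion}
\end{equation}
If $P=P_i$ with $i<n$, then (b) follows from \eqref{eq:update} with $\gamma=\beta_l\vee P$ and $a=c_k^{l,P}$. If $P_*\preceq P$, then all $P_j$ are $P_G$-measurable. Only the sets $U,S_1,\dots,S_n$ then add conditional entropy, and (b) again holds. This completes the recursion.

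Let $\cD\subset\cA$ be the invariant algebra generated by all the $\beta_k$.

\smallskip
\noindent\emph{Step 2: a dichotomy for ergodic measures.}
Let $\nu\in\cM^e(\hX)$ and $h:=\lim_kh_\nu(\beta_k)$. By (a), $h\leq t$. We claim that
\begin{equation}
h<t\quad\Longrightarrow\quad\cA\subset\sigma(\cD)\ \text{modulo }\nu .
\label{eq:dichotomy}
\end{equation}
Suppose that $h<t$ and that the inclusion fails. By Lemma~\ref{lem:chain}(iii), there is $k_0$ with $1/k_0<t-h$ such that some member of $\cC_{k_0}$ is not $\sigma(\cD)$-measurable modulo $\nu$. Let $P$ be the least such member. It is nontrivial, and its predecessor in $\cC_{k_0}$ is measurable. By (E2) and Lemma~\ref{lem:chain}(ii),
\begin{equation}
h_\nu(\beta_l\vee P)\leq h+1/k_0=:t-4s\quad\text{for every }l,
\label{eq:slack}
\end{equation}
where $s>0$.

Call a set $S\in\cD$ \emph{revealing} if all atoms of $P^S$ belong to $\cD$. There are countably many revealing sets. Since $P$ is not $\sigma(\cD)$-measurable modulo $\nu$, their union has measure $1-\varepsilon$ for some $\varepsilon>0$.

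Consider $E:=\{\sum_{k\geq k_0}\chi_k^P=+\infty\}$. For every $g\in G$, the first slowness requirement gives
\[
\sum_{k\geq k_0}\int|\chi_k^P\circ g-\chi_k^P|\,d\nu<+\infty .
\]
Thus $E$ is invariant modulo $\nu$. By \eqref{eq:sandwich}, each set $\{\chi_k^P>0\}$ lies in a revealing set, so $\nu(E)<1$. Ergodicity gives $\nu(E)=0$. For $k\geq l\geq k_0$, induction on \eqref{eq:c-recursion} yields
\[
c_k^{l,P}\leq t\Bigl(1-\prod_{j=l}^{k-1}(1-\chi_j^P)\Bigr)+\sum_{j=l}^{k-1}\eta_j
\leq t\min\Bigl\{1,\sum_{j\geq l}\chi_j^P\Bigr\}+2^{-l}t .
\]
By dominated convergence, we can fix $l\geq k_0$ such that $\int c_k^{l,P}\,d\nu\leq s\varepsilon/2$ for every $k\geq l$. By \eqref{eq:bounds} and \eqref{eq:slack}, some $b\in\cB(\beta_l\vee P)$ has $\int b\,d\nu<t-3s$.

Let $k\to\infty$ through the stages that treat $(l,P,b)$. At these stages $\bar d=\mathsf R_{r_k}b+\mathsf R_{r_k}c_k^{l,P}$. Lemma~\ref{lem:resolvent}(iii) and Markov's inequality give
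\[
\nu(\mathsf R_{r_k}b>t-2s)\longrightarrow0,\qquad
\nu\bigl(\mathsf R_{r_k}c_k^{l,P}>s\bigr)\leq\varepsilon/2 .
\]
Also $t_k-\eta_k\geq t-s$ for large $k$. By \eqref{eq:Si}, the set $S_n$ of stage $k$ eventually has measure greater than $1-\varepsilon$. But this set is revealing, since $P_n=P$. This contradiction proves \eqref{eq:dichotomy}.

\smallskip
\noindent\emph{Step 3: passage to continuous functions.}
We recover the sets in $\cD$ from staircase functions; the idea of building continuous factors out of sets with null boundaries goes back to \cite{ShubWeiss1991,Lindenstrauss1995}. The continuous functions on $X$ that are measurable with respect to $\sigma(\cD)\vee\cZ$ form a closed invariant unital subalgebra of $C(X)$. It contains the functions lifted from $Z$, and so it defines factor maps $X\xrightarrow{\varphi}Y\to Z$. Let $\cY$ be the preimage of the Borel $\sigma$-algebra of $Y$. Then $\cZ\subset\cY\subset\sigma(\cD)\vee\cZ$.

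Let $B\in\cD$, and let $V\supset\overline B$ be open. Take the set $U\in\cD$ from \eqref{eq:second-task} for the task $(B,m)$, with $m$ large. Then $B':=B\cup U\in\cD$ satisfies $\overline B\subset\Int B'$ and $\overline{B'}\subset V$. Repeating this as in the proof of Urysohn's lemma, we obtain sets $B_q\in\cD$, indexed by the dyadic rationals $q\in[0,1]$, with
\[
B_0=B,\qquad\overline{B_1}\subset V,\qquad\overline{B_q}\subset\Int B_{q'}\quad(q<q').
\]
The function $x\mapsto\inf(\{q:x\in B_q\}\cup\{1\})$ is continuous and $\sigma(\cD)$-measurable. It equals $0$ on $\overline B$ and $1$ outside $V$. Letting $V$ decrease to $\overline B$ shows that $\overline B\in\cY$.

Now let $\mu\in\cM^e(X)$. If $h_\mu(X|Z)=0$, then $h_{\varphi_*\mu}(Y|Z)=0$, as required. Otherwise $\mu(\partial B)=0$ for every $B\in\cD$, so $\cY=\sigma(\cD)\vee\cZ$ modulo $\mu$. The measure $\nu:=\iota_*\mu$ on $\hX$ is ergodic and is isomorphic to $\mu$ over $Z$. By (E2),
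\[
h_{\varphi_*\mu}(Y|Z)=\lim_{k\to\infty}h_\nu(\beta_k)\leq t .
\]
If equality holds, then $h_\mu(X|Z)\geq t$. If the inequality is strict, then \eqref{eq:dichotomy} shows that $\cY$ is the full Borel $\sigma$-algebra modulo $\mu$. In that case $\varphi$ is a measure isomorphism, and $h_\mu(X|Z)=h_{\varphi_*\mu}(Y|Z)<t$. Both assertions of the theorem follow.
\end{proof}

\begin{corollary}
\label{cor:absolute}
Let $X$ be a $G$-system with $\htop(X)<+\infty$.
\begin{enumerate}
\item For every $0\leq t\leq\htop(X)$ there is a factor map $\varphi\colon X\to Y$ such that $\htop(X|Y)=\htop(X)-t$ and
\[
\htop(\varphi(X'))=\min\{t,\htop(X')\}
\]
for every nonempty closed invariant set $X'\subset X$.
\item For every factor map $X\to Z$, each number between $\htop(Z)$ and $\htop(X)$ is the topological entropy of an intermediate factor.
\end{enumerate}
In particular, Questions~\ref{ques:SW} and~\ref{ques:hereditary} have affirmative answers.
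\end{corollary}

\begin{proof}
We use the variational principle, the Abramov--Rokhlin addition formula \cite{WardZhang1992}, and the fact that every ergodic measure on a factor has an ergodic lift.

For (i), take $Y$ trivial if $t=0$. Otherwise apply Theorem~\ref{thm:factor} with $Z$ trivial. Every ergodic $\mu$ then satisfies $h_{\varphi_*\mu}(Y)=\min\{t,h_\mu(X)\}$ and $h_\mu(X|Y)=\max\{0,h_\mu(X)-t\}$. Take suprema over $\cM^e(X')$ and $\cM^e(X)$, respectively.

For (ii), the intermediate factor given by Theorem~\ref{thm:factor} has topological entropy
\[
\sup_{\mu\in\cM^e(X)}\bigl(h_\mu(X)-\max\{0,h_\mu(X|Z)-t\}\bigr).
\]
This expression is $1$-Lipschitz in $t$. It equals $\htop(Z)$ at $t=0$, where we take $Y=Z$, and it equals $\htop(X)$ for large $t$.
\end{proof}

\begin{remark}
Finiteness of entropy enters Section~\ref{sec:factor} only through Theorem~\ref{thm:boundary}. The conclusion of Theorem~\ref{thm:factor} therefore also holds whenever $X$ has the small boundary property, for example when $X$ is zero-dimensional. For such systems an ergodic measure of infinite entropy, which rules out hereditary lowering over subsets \cite{Wang2026}, does not prevent hereditary lowering by a factor map.
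\end{remark}

\begin{remark}
The factor $Y$ cannot in general be a subshift, even when $X$ is one. Let $X=\{0,1\}^\Z$, let $Z$ be trivial, and suppose that $0<t<s\log2$ with $s<1$. Let $\mu$ be the mixture of the uniform Bernoulli measure, with weight $s$, and a fixed point. Then $\mu$ is a limit of ergodic measures of entropy greater than $t$. Their images all have entropy $t$, whereas $\varphi_*\mu$ has entropy $st$. Hence the entropy function of $Y$ is not upper semicontinuous.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMR}
A.~Alpeev, T.~Meyerovitch and S.~Ryu, \emph{Predictability, topological entropy and invariant random orders}, arXiv:1812.10833.

\bibitem{CoverThomas2006}
T.~M. Cover and J.~A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{DownarowiczSerafin2002}
T.~Downarowicz and J.~Serafin, \emph{Fiber entropy and conditional variational principles in compact non-metrizable spaces}, Fund. Math. \textbf{172} (2002), 217--247.

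\bibitem{GLT2016}
Y.~Gutman, E.~Lindenstrauss and M.~Tsukamoto, \emph{Mean dimension of $\Z^k$-actions}, Geom. Funct. Anal. \textbf{26} (2016), 778--817.

\bibitem{HYZ2010}
W.~Huang, X.~Ye and G.~Zhang, \emph{Lowering topological entropy over subsets}, Ergodic Theory Dynam. Systems \textbf{30} (2010), 181--209.

\bibitem{HYZ2014}
W.~Huang, X.~Ye and G.~Zhang, \emph{Lowering topological entropy over subsets revisited}, Trans. Amer. Math. Soc. \textbf{366} (2014), 4423--4442.

\bibitem{KerrLi2016}
D.~Kerr and H.~Li, \emph{Ergodic Theory: Independence and Dichotomies}, Springer, 2016.

\bibitem{Kieffer1975}
J.~C. Kieffer, \emph{A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space}, Ann. Probab. \textbf{3} (1975), 1031--1037.

\bibitem{Lindenstrauss1995}
E.~Lindenstrauss, \emph{Lowering topological entropy}, J. Anal. Math. \textbf{67} (1995), 231--267.

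\bibitem{Lindenstrauss1999}
E.~Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{89} (1999), 227--262.

\bibitem{McGoffPavlov}
K.~McGoff and R.~Pavlov, \emph{Ubiquity of entropies of intermediate factors}, arXiv:2005.05198.

\bibitem{Meyerovitch2026}
T.~Meyerovitch, \emph{A new notion of dimension for dynamical systems and shift embeddability}, arXiv:2601.13161.

\bibitem{OrnsteinWeiss1987}
D.~S. Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Anal. Math. \textbf{48} (1987), 1--141.

\bibitem{ShubWeiss1991}
M.~Shub and B.~Weiss, \emph{Can one always lower topological entropy?}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 535--546.

\bibitem{Sinai1964}
Ya.~G. Sinai, \emph{On a weak isomorphism of transformations with invariant measure}, Mat. Sb. \textbf{63} (1964), 23--42.

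\bibitem{Tao2016}
T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{Wang2026}
X.~Wang, \emph{Hereditary lowerability of topological dynamical systems}, arXiv:2608.07115.

\bibitem{WardZhang1992}
T.~Ward and Q.~Zhang, \emph{The Abramov--Rokhlin entropy addition formula for amenable group actions}, Monatsh. Math. \textbf{114} (1992), 317--329.

\end{thebibliography}

\end{document}
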